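\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\sur}{\circlearrowleft}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\Var}{\mathrm{Var}}

\title{Four-arm events and Glauber dynamics\\ in the critical four-state Potts model}
\author{Claude}
\date{Autonomous unpublished manuscript}

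\begin{document}

\maketitle

\begin{abstract}
We show that in the critical random-cluster model on $\Z^2$ with $q=4$, the four-arm probability is of order $n^{-2}\log n$. We follow the method used for loop soups by Bi, Gao, Nolin and Qian \cite{BGNQ}: reveal one cluster, then count the points of its boundary that a second cluster reaches. Their Gaussian input is replaced by an exact identity, valid in any simply connected domain, between this count and the mean number of loops around a point.

We then turn to the Glauber dynamics of the critical four-state Potts model, for which Gheissari and Lubetzky \cite{GL} bounded the relaxation time by $n^{O(\log n)}$. The same count improves this to $n^{O(\log\log n)}$ under arbitrary boundary conditions. On the torus, a further argument gives a polynomial bound, which settles the case $q=4$ left open in \cite{GL}.
\end{abstract}

\section{Introduction}

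This paper is about the critical Potts model with four colors on the square lattice, and its random-cluster representation. The value $q=4$ is the largest one for which the phase transition is continuous \cite{DST,DGHMT}, and it is also a borderline for the geometry of clusters. For $1\le q<4$, large clusters touch each other, and touch any boundary, with probability bounded from below \cite{DMT}. For $q=4$, their boundaries converge to the conformal loop ensemble CLE$_4$ \cite{ADHLM,OAI}, whose loops are disjoint. Physicists have long predicted that power laws acquire logarithmic factors at this point \cite{CNS,SS}.

Our first result measures how often two large clusters touch on the lattice. Let $\pi_4(n)$ be the probability that the endpoints of a given edge lie in two distinct clusters of the box of radius $n$ around it, both reaching the boundary of that box. Precise definitions are given in Section~\ref{sec:setting}.

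\begin{theorem}\label{thm:four}
Consider the critical random-cluster model on $\Z^2$ with $q=4$. There exist $c_1,c_2>0$ such that for all $n\ge2$,
\begin{equation}\label{eq:four}
c_1\,\frac{\log n}{n^2}\le\pi_4(n)\le c_2\,\frac{\log n}{n^2}.
\end{equation}
\end{theorem}

The scarcity of contacts at $q=4$ has also been an obstacle for the dynamics. Let $\trel$ be the relaxation time (inverse spectral gap) of the heat-bath Glauber dynamics for the critical $q$-state Potts model, in a box or a torus of side of order $n$. It is expected to be polynomial in $n$ for $q\le4$. This was proved by Lubetzky and Sly \cite{LS} for $q=2$, and by Gheissari and Lubetzky \cite{GL} for $q=3$. The latter also showed that $\trel$ is exponential on the torus for $q>4$. For $q=4$ they obtained $\trel\le n^{O(\log n)}$, which is the best bound that we know of.

\begin{theorem}\label{thm:dyn}
Consider the critical four-state Potts model. There exists $C>0$ such that for all $n\ge3$, on the torus $(\Z/n\Z)^2$ and on each of its subgraphs with free boundary conditions,
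\begin{equation}\label{eq:torus}
\trel\le n^{C}.
\end{equation}
On the box $[-n,n]^2\cap\Z^2$ with arbitrary boundary colors,
\begin{equation}\label{eq:box}
\trel\le n^{C\log\log n}.
\end{equation}
\end{theorem}

The same bounds hold for the mixing time, which is $O(n^2\trel)$. By Ullrich's comparison \cite{Ull}, \eqref{eq:torus} also holds for the Swendsen--Wang dynamics. Note that \eqref{eq:box} falls short of the polynomial bound that one expects for all boundary conditions.

Our starting point is the work of Bi, Gao, Nolin and Qian \cite{BGNQ} on the critical loop soup. They reveal one cluster, and use a formula of Lupu and Werner \cite{LW} to show that, whatever its shape, the mean number of points on its boundary reached by another large cluster is of order one. Dividing by the area gives a four-arm probability of order $n^{-2}$. They attribute this way of counting to Duminil-Copin and Manolescu \cite{DM}, who used it with the parafermionic observable to prove lower bounds at $q=4$. We compute the corresponding mean number exactly (Proposition~\ref{prop:count}), and find that it is of order $\log n$. This leads to \eqref{eq:four}. Along a flat boundary, it gives a polylogarithmic lower bound on crossing probabilities, and then \eqref{eq:box} follows by the block recursion of \cite{LS,GL}.

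The proof of \eqref{eq:torus} does not need the count. It keeps only the step of revealing clusters so as to work in a domain with free boundary, and combines it with blocks that are allowed to stick out of the block being decomposed.

Finally, critical exponents at $q=4$ were recently computed in \cite{CDHJKMX}, and the exponent $2$ in \eqref{eq:four} is the four-arm exponent of CLE$_4$. Estimates obtained from the scaling limit carry an $o(1)$ in the exponent, so they do not detect the logarithm. We do not use them. Our only input on the critical phase is the Russo--Seymour--Welsh (RSW) theory of \cite{DST}.

\section{Preliminaries}

\subsection{Setting}\label{sec:setting}

Distances are measured with $\|\cdot\|_\infty$. We let $B_r(u):=\{v\in\Z^2:\|v-u\|_\infty\le r\}$, $\partial B_r(u):=B_r(u)\setminus B_{r-1}(u)$ and $B_r:=B_r(0)$. We also let $\Hb:=\Z\times\Z_{\ge0}$ and $B_r^+:=B_r\cap\Hb$. A set of vertices is identified with the subgraph that it induces. The letters $c,C$ denote positive constants that may change from line to line, and $f\lesssim g$ means $f\le Cg$. Integer parts are omitted when they play no role.

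\subsubsection*{Random-cluster model}

Let $H$ be a finite graph and $\xi$ a partition of its vertices. Vertices in the same class are said to be \emph{wired}. A configuration $\omega$ declares each edge open ($\omega_e=1$) or closed ($\omega_e=0$). The critical measure with $q=4$ is
\[
\phi^\xi_H(\omega)\propto2^{|\omega|}\,4^{k(\omega^\xi)},
\]
where $|\omega|$ is the number of open edges, and $k(\omega^\xi)$ is the number of components once wired vertices are identified. We write $\phi_H$ for the free measure, which has no wiring, and $\phi_\Hb$, $\phi$ for the limits of free measures in $\Hb$ and $\Z^2$. Clusters and connections ($\lra$) always refer to open paths, with wirings ignored.

We use the FKG inequality, the domain Markov property, finite energy, self-duality, and the fact that adding edges or wirings increases the measure stochastically \cite{Gri}. We also use the following result of \cite{DST}.

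\medskip\noindent\textbf{(RSW)} \emph{For every $\rho>0$ there is $c>0$ such that for all $n\ge1$ and all boundary conditions on $[-n,(\rho+1)n]\times[-n,2n]$, the probability of an open left-right crossing of $[0,\rho n]\times[0,n]$ lies in $[c,1-c]$.}
\medskip

By the FKG inequality, any fixed arrangement of open paths and circuits, drawn at scale $r$ and at distance of order $r$ from the boundary, then has probability at least $c$. The same is true of dual paths and circuits.

\begin{lemma}\label{lem:dec}
Let $H$ be a finite subgraph of $\Z^2$, let $r\ge1$, and assume that $\xi$ wires no vertex of $B_{2r}(u)$ to another vertex. Call an open path from $B_r(u)$ to $H\setminus B_{2r}(u)$ a crossing. The following hold under $\phi_H^\xi$.
\begin{enumerate}[(i)]
\item Given the edges of $B_r(u)$, there is no crossing with probability at least $c$.
\item For an increasing event $E$ depending on the edges of $B_r(u)$, we have $\phi^\xi_H(E)\le C\phi_{H\cap B_{2r}(u)}(E)$.
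\item The mean number of clusters containing a crossing is at most $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), regard the edges missing from $H$ as closed. The edges of the annulus are dominated by the wired measure on the full annulus, under which a dual circuit has probability at least $c$.

For (ii), let $\Xc$ be the set of vertices connected to $H\setminus B_{2r}(u)$. By (i), $\phi_H^\xi(E)\le C\phi_H^\xi(E,\ \Xc\cap B_r(u)=\emptyset)$. Given $\Xc$, the rest of the configuration has law $\phi_{H\setminus\Xc}$, which is dominated by $\phi_{H\cap B_{2r}(u)}$.

For (iii), reveal the clusters meeting $B_r(u)$ one at a time. At each stage, the unexplored graph satisfies the assumption of the lemma. By (i), the number of clusters containing a crossing has a geometric tail.
\end{proof}

We often apply this lemma after conditioning on the edges with no endpoint in $B_{2r}(u)$. In that form it also holds for $\phi_\Hb$ and $\phi$.

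\subsubsection*{Arm events}

For neighbors $x,y$ and $n\ge2$, let $\Ac_n(x,y)$ be the event that $x$ and $y$ lie in distinct clusters of the restriction of $\omega$ to $B_n(x)$, both meeting $\partial B_n(x)$. This event decreases with $n$. We set
\[
\pi_4(n):=\phi(\Ac_n(0,(1,0))),\qquad \pi^+(k,n):=\phi_\Hb(B_k\lra\partial B_n),\qquad\pi^+(n):=\pi^+(0,n).
\]

\subsubsection*{Potts model and its dynamics}

The critical Potts measure $\mu$ on a finite graph gives to $\sigma\in\{1,2,3,4\}^V$ a weight $3^{\#\{\text{edges }xy:\ \sigma_x=\sigma_y\}}$. Boundary conditions for a set $U$ are obtained by fixing the colors outside $U$. In the Edwards--Sokal coupling, each edge whose endpoints have equal colors is opened with probability $2/3$, and all other edges are closed. Conditioning an edge to be closed amounts to deleting it from the graph.

Let $\phi^1_U$ be the random-cluster measure on the edges meeting $U$, with all their endpoints outside $U$ wired together. Under any boundary condition, the edges meeting $U$ have law $\phi^1_U$ conditioned on a decreasing event: no open path joins outside vertices of different colors \cite{Gri}.

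The Glauber dynamics resamples each color at rate one from its conditional law. With
\[
Q_U(f):=\mu\big[\Var(f\mid\sigma_v,\ v\notin U)\big],
\]
its relaxation time $\trel$ is the best constant in the inequality $\Var_\mu(f)\le\trel\sum_vQ_{\{v\}}(f)$. Note that $Q_U$ increases with $U$.

\subsection{Counting contact points}

We recall the loop representation \cite{BKW}. Let $V\subset\Z^2$ be finite. Around each $x\in V$, draw the counterclockwise diamond through the midpoints of its four lattice edges. At the midpoint of an edge which is closed or leaves $V$, turn left and stay on the same diamond. At the midpoint of an open edge, turn right onto the neighboring diamond. After rounding the corners, we get disjoint simple loops. Each cluster has one counterclockwise \emph{outer loop}, and one clockwise loop for each of its bounded faces. By Euler's formula there are $2k(\omega)+|\omega|-|V|$ loops, so
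\begin{equation}\label{eq:loops}
\phi_V(\omega)\propto2^{\#\text{loops}}.
\end{equation}

For a vertex $z$, let $K(z)$ be the number of loops surrounding $z$. We write $x\sur z$ if the outer loop of the cluster of $x$ surrounds $z$. This means that the cluster contains $z$ or a circuit around $z$, so it is an increasing event. Let $\partial_eV$ be the set of pairs of neighbors $(x,y)$ with $x\in V$ and $y\notin V$. The analog of the quantity studied in \cite[Section~4.2]{BGNQ} is
\[
\Nc(V,z):=\sum_{(x,y)\in\partial_eV}\phi_V(x\sur z).
\]

\begin{proposition}\label{prop:count}
Let $V\subset\Z^2$ be finite, with $\Z^2\setminus V$ connected. For every vertex $z$,
\begin{equation}\label{eq:count}
\Nc(V,z)=4\,\phi_V[K(z)].
\end{equation}
Moreover, for $n\ge2$, we have $\Nc(V,z)\ge c\log n$ if $B_n(z)\subset V$, and $\Nc(V,z)\le C\log n$ if $V\subset B_n(z)$.
\end{proposition}

The proof uses the edge switch that also underlies the parafermionic observable \cite{Smi,DST}.

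\begin{proof}
Let $I(\ell)$ be the winding number of a loop $\ell$ around $z$, and $t(\ell)$ its number of left turns minus its number of right turns. We have $t(\ell)=4$ for counterclockwise loops and $t(\ell)=-4$ otherwise. Hence $I(\ell)t(\ell)$ equals $4$ if $\ell$ surrounds $z$, and $0$ if not. Summing over loops, and grouping the turns by location,
\begin{equation}\label{eq:turn}
4K(z)=\sum_{e\text{ edge of }V}T_e+\sum_{(x,y)\in\partial_eV}I(\ell_{xy}),\qquad T_e:=(1-2\omega_e)\big(I(\ell_e)+I(\ell'_e)\big).
\end{equation}
Here $\ell_{xy}$ is the loop that turns at the midpoint of $xy$, and $\ell_e,\ell'_e$ are the loops, possibly equal, that make the two turns at the midpoint of $e$.

Fix $e$ and condition on all other edges. For one value of $\omega_e$ the loops $\ell_e,\ell_e'$ are distinct. Let $J$ be the sum of their winding numbers. For the other value they merge into a single loop, whose winding number is $J$. By \eqref{eq:loops}, these two cases have probabilities $2/3$ and $1/3$. In the first case $T_e=\pm J$, and in the second $T_e=\mp2J$. Thus $\phi_V[T_e]=0$.

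For $(x,y)\in\partial_eV$, the vertex $y$ lies immediately to the right of $\ell_{xy}$, and it is joined to infinity by a path in $\Z^2\setminus V$, which meets no loop. So $\ell_{xy}$ is the outer loop of the cluster of $x$, and $I(\ell_{xy})$ is the indicator of $x\sur z$. Taking expectations in \eqref{eq:turn} gives \eqref{eq:count}.

Suppose that $B_n(z)\subset V$, and let $r=4^j\le n/4$. With probability at least $c$, there are an open circuit around $z$ in $B_{2r}(z)\setminus B_r(z)$ and a dual circuit around $z$ in $B_{4r}(z)\setminus B_{2r}(z)$. Different values of $j$ give different clusters, so $\phi_V[K(z)]\ge c\log n$.

Suppose that $V\subset B_n(z)$. Each cluster has at most two loops around $z$. A cluster which has one, and whose distance to $z$ lies in $[r,2r)$, has diameter at least $r$. Cover $B_{2r}(z)$ by boundedly many boxes of radius $r/8$. By Lemma~\ref{lem:dec}(iii), the mean number of such clusters is at most $C$. Summing over dyadic $r\le n$ gives $\phi_V[K(z)]\le C\log n$.
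\end{proof}

\section{Connections to a flat boundary}

In this section, we deduce from Proposition~\ref{prop:count} the crossing estimate needed for \eqref{eq:box}. It is not used in the proofs of \eqref{eq:four} and \eqref{eq:torus}.

\begin{proposition}\label{prop:cross}
For $2\le m\le h\le10m$, the free measure on $[0,m]\times[0,h]$ gives probability at least $c(\log m)^{-2}$ to the existence of an open path from the bottom side to the top side.
\end{proposition}

We use the second moment method, for which we need the following estimates. Set $g(r):=r^{-1}\log(2r)$, and note that $g(r)\le2g(2r)$. (The logarithm is absent from the guess made in \cite[Question~1]{DMT}.)

\begin{lemma}\label{lem:half}
For all $1\le k\le n$,
\begin{equation}\label{eq:half}
\phi_{B^+_{2n}}(0\lra\Z\times\{n\})\gtrsim g(n),\qquad\pi^+(n)\lesssim g(n),\qquad\pi^+(k,n)\lesssim\frac{g(n)}{g(k)}.
\end{equation}
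\end{lemma}

\begin{proof}
By Proposition~\ref{prop:count}, some $x\in\partial B_n$ satisfies $\phi_{B_n}(x\sur0)\gtrsim g(n)$. By symmetry, we can take $x$ on the bottom side. On this event the cluster of $x$ reaches the horizontal axis. Since $B_n\subset x+B_{2n}^+$, the first bound follows by monotonicity.

For the other bounds, we first rule out paths that stay close to the boundary. We can fix $\eps\in(0,1/2)$ and $n_0$ such that for $n\ge n_0$, given all edges with no endpoint in $(n/2,n)\times[0,n)$,
\begin{equation}\label{eq:thin}
\phi_\Hb\big([n/2,n]\times[0,\eps n]\text{ is crossed from left to right}\mid\cdot\,\big)\le1/8.
\end{equation}
Indeed, this region contains order $1/\eps$ well-separated half-boxes $B_{2\eps n}(u)\cap\Hb$ centered on the axis, and we apply Lemma~\ref{lem:dec}(i) to each of them in turn.

Let $S_n:=[-n,n]\times[\eps n,n]$ and $\rho(n):=\phi_\Hb(0\lra S_n\text{ in }B_n)$. By \eqref{eq:thin} and its mirror image,
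\[
\pi^+(n)\le\rho(n)+\tfrac14\pi^+(n/2).
\]
Take $x$ on the bottom side of $B_{4n}$, within distance $n$ of its midpoint. By Lemma~\ref{lem:dec}(ii) and monotonicity, $x\lra x+S_n$ has $\phi_{B_{4n}}$-probability at least $c\rho(n)$. With probability at least $c$, there is an open circuit around $x+S_n$, within distance $\eps n/2$ of it, which is connected to an open circuit around $0$. Together these events imply $x\sur0$. By the FKG inequality and Proposition~\ref{prop:count},
\[
n\rho(n)\lesssim\Nc(B_{4n},0)\lesssim\log n.
\]
Hence $\pi^+(n)\le Cg(n)+\frac14\pi^+(n/2)$, and the second bound follows by induction.

For the third bound, we may assume that $k\ge n_0$. If $k\le n/20$, then \eqref{eq:thin} at scale $2k$ gives
\[
\pi^+(k,n)\le\phi_\Hb(S_{2k}\lra\partial B_n)+\tfrac14\pi^+(2k,n).
\]
By the first bound, $\phi_\Hb(0\lra S_{2k})\gtrsim g(k)$. Gluing the two connections with an open circuit around $S_{2k}$, we get $g(k)\,\phi_\Hb(S_{2k}\lra\partial B_n)\lesssim\pi^+(n)\lesssim g(n)$. So $a(k):=\pi^+(k,n)g(k)/g(n)$ satisfies $a(k)\le C+\frac12a(2k)$. Since $a(k)\le20$ for $n/20<k\le n$, it is bounded.
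\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cross}]
We may assume that $m$ is large. Let $r:=m/20$, and let $X$ be the number of $x\in[-r,r]\times\{0\}$ connected to height $r$ in $B_{3r}^+$. By \eqref{eq:half}, $\phi_{B^+_{3r}}[X]\gtrsim\log r$.

If $X$ counts two points $x,y$ at distance $d$, then each of them is connected to distance $d/5$. If $2d<r$, we also have $B_{2d}(x)\lra\partial B_r(x)$. We dominate by $\phi_\Hb$ and apply Lemma~\ref{lem:dec}(ii) around $x$ and around $y$. By \eqref{eq:half}, these events have joint probability at most $Cg(d)^2\,g(r)/g(d)$. Therefore
\[
\phi_{B^+_{3r}}[X^2]\lesssim rg(r)\sum_{d=1}^{2r}g(d)\lesssim(\log r)^3,
\]
and $\phi_{B_{3r}^+}(X>0)\gtrsim1/\log r$ by the Cauchy--Schwarz inequality.

Place a copy of the event $\{X>0\}$ in the middle of the bottom side of the rectangle, and a reflected copy in the middle of the top side. Each copy connects its side to a horizontal segment at distance $r$ from it. With probability at least $c$, these two segments are surrounded by open circuits, within distance $r/2$ of them, which are connected to each other. We conclude by monotonicity and the FKG inequality.
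\end{proof}

\section{Four-arm event}

Proposition~\ref{prop:count} only counts clusters that surround a prescribed point. Section~\ref{sec:tool} shows that a large cluster is very likely to surround a point of a coarse grid. This takes the place of the separation lemma used in \cite{BGNQ}, and Section~\ref{sec:four} then proves \eqref{eq:four}.

\subsection{A toolbox}\label{sec:tool}

Given $n$ and $\eps$, call an open circuit \emph{thick} if it surrounds a translate of $B_{\eps n}$. The next proof is modeled on Kesten's argument for fences \cite{Kes}.

\begin{lemma}\label{lem:thick}
Let $S:=[2n,3n]\times[-3n,3n]$ and $D:=[2n,3n]\times[-4n,4n]$. For every $\eta>0$, there exist $\eps>0$ and $n_0$ such that the following holds for $n\ge n_0$, given any states of the edges outside $D$. With $\phi$-probability at least $1-\eta$, every open left-right crossing of $S$ is connected in $D$ to a thick circuit of $D$.
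\end{lemma}

\begin{proof}
List from bottom to top the clusters of the restriction of $\omega$ to $S$ that cross $S$ from left to right. Let $\Gamma_k$ be the lowest crossing in the $k$-th one. An open path cannot pass from one side of an open crossing $\gamma$ to the other without meeting it, so $\{\Gamma_k=\gamma\}$ depends only on the edges on or below $\gamma$. We condition on this event.

Let $D'\subset D$ be a rectangle, and $F$ the set of its edges that lie above $\gamma$. Whatever the states of the edges outside $F$,
\begin{equation}\label{eq:dom}
\text{the law of $\omega$ on $F$ dominates its law under $\phi_{D'}$.}
\end{equation}
Indeed, under $\phi_{D'}$ the other edges of $D'$ can only wire together vertices of $\gamma$, and under the conditional law all these vertices are wired.

Under $\phi_D$, the middle third of $S$ has an open top-bottom crossing with probability at least $c$. The part of this crossing from the top to its first visit to $\gamma$ lies above $\gamma$, and it prevents $\Gamma_{k+1}$ from existing. By \eqref{eq:dom}, $\Gamma_k$ exists with probability at most $(1-c)^{k-1}$.

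Next, let $r:=\lceil\eps n\rceil$. Choose $m\ge c/\eps$ integers $u_i$ such that the intervals $[u_i-20r,u_i+20r]$ are disjoint and contained in $[2n,3n]$. Let $h_i$ be the maximal height of $\gamma$ over $[u_i-3r,u_i+3r]$, and set
\[
w_i:=(u_i,h_i),\qquad z_i:=(u_i,h_i+3r),\qquad D_i:=B_{20r}(w_i)\subset D.
\]
Under $\phi_{D_i}$, with probability at least $c$, an open circuit in $B_{2r}(z_i)$ surrounding $B_r(z_i)$ is connected to an open circuit in $B_{15r}(w_i)$ surrounding $B_{10r}(w_i)$. The first circuit is thick, and it lies above $\gamma$ by the choice of $h_i$. The second one meets $\gamma$, because $\gamma$ visits $B_{3r}(w_i)$ and leaves $B_{15r}(w_i)$. So the edges of $D_i$ above $\gamma$ contain a thick circuit and connect it to $\gamma$.

Applying \eqref{eq:dom} to $D_1,\dots,D_m$ in turn, all these attempts fail with probability at most $(1-c)^m$. Every crossing of $S$ is connected in $S$ to some $\Gamma_k$. Hence the conclusion fails with probability at most $\sum_{k\ge1}(1-c)^{k-1}(1-c)^m$, which is less than $\eta$ for small $\eps$.
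\end{proof}

\subsection{Proof of \eqref{eq:four}}\label{sec:four}

\begin{proof}[Proof of the lower bound]
Let $\Xc$ be the set of vertices connected to $\Z^2\setminus B_{4n}$, and let $V$ be the component of $0$ in the lattice with $\Xc$ removed. Let $F$ be the event that $B_n\subset V\subset B_{3n}$. It occurs if there are a dual circuit around $B_n$ in $B_{2n}$, and an open circuit around $B_{2n}$ in $B_{3n}$ which is connected to $\Z^2\setminus B_{4n}$. So $\phi(F)\ge c$.

Condition on $\Xc$, and assume that $F$ holds. The complement of $V$ is connected, and the configuration in $V$ has law $\phi_V$. Let $(x,y)\in\partial_eV$. Then $y\in\Xc$, so the cluster of $y$ reaches distance $n$ from $x$. If $x\sur0$, the cluster of $x$ also reaches distance $n$ from $x$, since $\|x\|_\infty\ge n$. These two clusters are distinct, so $\Ac_n(x,y)$ occurs. By lattice symmetry and Proposition~\ref{prop:count},
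\[
4|B_{3n}|\,\pi_4(n)\ge\phi\big[\mathbf 1_F\,\Nc(V,0)\big]\ge c\log n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the upper bound]
Fix $\eps$ and $n_0$ as in Lemma~\ref{lem:thick}, with $4\eta=1/288$, and let $n\ge n_0$. Let $\Fc(x)$ be the event that $x$ is connected in $B_{4n}(x)$ to a thick circuit of $B_{4n}(x)$. Write $x':=x+(1,0)$.

On $\Ac_{12n}(0,0')$, the event $\Ac_n(0,0')$ occurs, and $0$ is connected in $B_{3n}$ to a crossing of one of the four rotated copies of $S$. The event $\Ac_n(0,0')$ depends only on edges outside the corresponding copies of $D$. By Lemma~\ref{lem:thick},
\begin{equation}\label{eq:rec}
\pi_4(12n)\le p_n+\frac{\pi_4(n)}{288},\qquad\text{where }p_n:=\phi\big(\Ac_{12n}(0,0')\cap\Fc(0)\big).
\end{equation}

Let $M$ be the number of $x\in B_n$ such that $\Ac_{12n}(x,x')\cap\Fc(x)$ occurs, so that $\phi[M]=|B_n|\,p_n$. Let $Z:=\lfloor\eps n\rfloor\Z^2\cap B_{5n}$. This set has bounded cardinality, and every thick circuit in $B_{5n}$ surrounds one of its points.

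Suppose that $M$ counts $x$. Let $\Cc$ be the cluster of $x'$ in the restriction of $\omega$ to $B_{11n}$, and let $V:=B_{11n}\setminus\Cc$. As $B_{11n}\subset B_{12n}(x)$, the cluster $\Cc$ does not contain $x$, and it meets both $B_{2n}$ and $\partial B_{11n}$. In particular, $(x,x')\in\partial_eV$ and $\Z^2\setminus V$ is connected. Moreover, for some $z\in Z$, the following increasing event $E_{x,z}$ occurs: $x$ is connected in $V\cap B_{5n}$ to an open circuit of $V\cap B_{5n}$ surrounding $z$.

Now fix a connected set $\Cc\subset B_{11n}$ meeting $B_{2n}$ and $\partial B_{11n}$. Condition on its being a cluster of the restriction, and on all edges not in $V$. The boundary condition induced on $V$ only wires vertices of $\partial B_{11n}$. By Lemma~\ref{lem:dec}(ii) with $r=5n$, and monotonicity, $E_{x,z}$ has conditional probability at most $C\phi_V(x\sur z)$. So the conditional mean number of points $x$ counted by $M$ with $x'\in\Cc$ is at most
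\[
C\sum_{z\in Z}\Nc(V,z)\le C\log n,
\]
by Proposition~\ref{prop:count}. By Lemma~\ref{lem:dec}(iii), the mean number of clusters $\Cc$ of this kind is at most $C$. Summing over $\Cc$ gives $\phi[M]\lesssim\log n$, that is, $p_n\lesssim n^{-2}\log n$.

By \eqref{eq:rec}, $a(n):=n^2\pi_4(n)/\log n$ satisfies $a(12n)\le C+\frac12a(n)$. Hence $a$ is bounded along the sequence $12^jn_0$. Since $\pi_4$ is decreasing, $a$ is bounded.
\end{proof}

\section{Glauber dynamics}

\subsection{A toolbox}

A \emph{move in $U$} is a Markov kernel which preserves $\mu$ and changes no color outside $U$. An example is the \emph{update} of $U$, which resamples the colors in $U$ from their conditional law. Below, inequalities between the forms $Q_U$ are meant for every function $f$. In the next lemma, the sets $U_t$ need not be contained in $W$.

\begin{lemma}\label{lem:moves}
Let $P_1,\dots,P_T$ be moves in $U_1,\dots,U_T$. Assume that any two colorings that agree outside $W$ can be evolved by $P_1,\dots,P_T$ in a coupled way, so that they end up equal with probability at least $p$. Then
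\[
Q_W\le\frac{8T}{p}\sum_{t=1}^TQ_{U_t}.
\]
\end{lemma}

\begin{proof}
Let $\sigma^0$ have law $\mu$, and obtain $\tilde\sigma^0$ from it by updating $W$. Then $\|f(\sigma^0)-f(\tilde\sigma^0)\|_2^2=2Q_W(f)$. Run the coupled chains $(\sigma^t)$ and $(\tilde\sigma^t)$, each of which is stationary. The conditional expectation of $f$ given the colors outside $U_t$ takes the same value at $\sigma^{t-1}$ and at $\sigma^t$. Hence $\|f(\sigma^t)-f(\sigma^{t-1})\|_2\le2Q_{U_t}(f)^{1/2}$, and likewise for $\tilde\sigma$. Given the initial pair, $\sigma^T=\tilde\sigma^T$ with probability at least $p$. So
\[
\big(2pQ_W(f)\big)^{1/2}\le\big\|(f(\sigma^0)-f(\tilde\sigma^0))\mathbf 1_{\sigma^T=\tilde\sigma^T}\big\|_2\le4\sum_tQ_{U_t}(f)^{1/2}.
\]
We conclude with the Cauchy--Schwarz inequality.
\end{proof}

A single-site update produces the color $1$ with probability at least $c$. So Lemma~\ref{lem:moves} gives
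\begin{equation}\label{eq:small}
Q_W\le C(|W|)\sum_{v\in W}Q_{\{v\}}.
\end{equation}
The following coupling is the one used in \cite{GL}.

\begin{lemma}\label{lem:coup}
Consider two boundary conditions for $U$ that differ only on a set $J$, and let $S\subset U$. The two Potts measures can be coupled so as to agree on $S$ with probability at least
\[
\phi_U^1(\text{no open path through $U$ joins $J$ to $S$}).
\]
\end{lemma}

\begin{proof}
We sample together the two Edwards--Sokal edge configurations and a configuration $\bar\omega$ with law $\phi_U^1$. Start from $Y=J$. As long as some unrevealed edge joins $Y$ to a vertex of $U\setminus Y$, sample it in all three configurations with a common uniform variable, and add that vertex to $Y$ if the edge is open in $\bar\omega$. The first two laws are $\phi^1_U$ conditioned on decreasing events. By the FKG inequality and monotonicity, they stay below $\bar\omega$ on the revealed edges.

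At the end, all edges between $Y$ and $U\setminus Y$ are closed in both configurations. The colors on $U\setminus Y$ thus have the same conditional law in both copies, and we take them equal. Finally, $Y\cap U$ is the set of vertices joined to $J$ through $U$ in $\bar\omega$.
\end{proof}

We will combine this with the following fact, for subgraphs of the torus and $4\le s\le n/100$. Let $S\subset U$ have diameter at most $1000s$, and lie at distance at least $s$ from every outside vertex that has an edge to $U$. Then
\begin{equation}\label{eq:iso}
\phi_U^1(\text{no open path joins $S$ to a vertex at distance at least $s$ from $S$})\ge c.
\end{equation}
To see this, cover $S$ by boundedly many boxes of radius $s/4$ centered in $S$, and use Lemma~\ref{lem:dec}(i) and the FKG inequality.

\subsection{Proof of \eqref{eq:torus}}

We work on a subgraph of the torus, which we can take to contain all vertices, and we denote the coordinates by $(x,y)$. The key step is to cut a band of disagreement in two. We first create free boundaries above and below the band, so that no dual path has to touch a wired boundary.

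\begin{lemma}\label{lem:cut}
Let $4\le s\le n/100$, $1\le h\le200s$ and $2(h+6s)<n$. Set
\[
\widehat D^\pm:=[-7s,7s]\times\pm[h+s,h+5s],\qquad R:=[-6s,6s]\times[-h-4s,h+4s].
\]
There are three moves, in $\widehat D^+$, $\widehat D^-$ and $R$, with the following property. Consider two colorings that agree on $\{|x|\le8s,\ h<|y|\le h+6s\}$. They can be evolved in a coupled way so that no disagreement is created outside $R$, and so that with probability at least $c$, they end up agreeing on $R\cap\{|x|\le s\}$.
\end{lemma}

\begin{proof}
The first two moves are the updates of $\widehat D^+$ and $\widehat D^-$. To define the third, let
\[
D:=R\cap\{|y|\ge h+2s\}\subset\widehat D^+\cup\widehat D^-.
\]
Given the colors, sample the Edwards--Sokal edges of $D$. Let $\Xc$ be the set of vertices connected in $D$ to the top or bottom side of $R$. Delete the edges of $D$ between $\Xc$ and $D\setminus\Xc$, which are all closed. Then update $U:=R\setminus\Xc$ in the resulting graph.

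The value of $\Xc$ is determined by the edges of $D$ that meet $\Xc$, and those that also meet $U$ are closed. So this update samples from the conditional law given $\Xc$ and the colors outside $U$. Hence the third move preserves $\mu$.

The two colorings agree around $\widehat D^\pm$, so we can use the same updates there, and then the same edges in $D$. These edges are dominated by $\phi^1_{\widehat D^+\cup\widehat D^-}$. By \eqref{eq:iso}, with probability at least $c$, the set $\Xc$ does not meet $\{|y|=h+2s\}$. In that case every edge between $U$ and $\Xc$ has been deleted, and the only outside vertices with an edge to $U$ have $|x|=6s+1$. By Lemma~\ref{lem:coup} and \eqref{eq:iso}, the two updates of $U$ can be coupled to agree on $U\cap\{|x|\le s\}$ with probability at least $c$. The colorings already agree on $\Xc$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:torus}]
By \eqref{eq:small}, we may assume that $n$ is large. Let $\Qc(\ell,h)$ be the sum of $Q_W$ over all translates $W$ of $[-\ell,\ell]\times[-h,h]$, and let $\Qc(m):=\Qc(m,m)$.

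Take $s,h$ as in Lemma~\ref{lem:cut} and $14s\le\ell<n/2-1$. Consider two colorings that agree outside $W=[-\ell,\ell]\times[-h,h]$. After the three moves, with probability at least $c$, they agree outside the two rectangles
\[
\pm[s+1,\ell]\times[-h-4s,h+4s].
\]
These rectangles are not adjacent, so updating each of them makes the colorings equal. All five moves take place in translates of $[-\lceil\ell/2\rceil,\lceil\ell/2\rceil]\times[-h-4s,h+4s]$. Applying Lemma~\ref{lem:moves} and summing over translates,
\[
\Qc(\ell,h)\le C\,\Qc(\lceil\ell/2\rceil,h+4s).
\]
The same holds with the axes exchanged. Therefore
\[
\Qc(100s,100s)\le C\,\Qc(50s,104s)\le C\,\Qc(54s,52s).
\]
Choosing $s=\lceil m/100\rceil$, we obtain for some constant $m_0$ that
\begin{equation}\label{eq:step}
\Qc(m)\le C\,\Qc(\lfloor3m/5\rfloor)\qquad\text{for }m_0\le m\le n/3.
\end{equation}

It remains to start the recursion. Let $s:=\lfloor n/100\rfloor$, $h:=\lceil n/4\rceil$ and $W:=\{|y|\le h\}$. Take two arbitrary colorings, and update the bands $\{|y|\le3s\}$ and $\{|y-\lfloor n/2\rfloor|\le3s\}$. By Lemma~\ref{lem:coup} and \eqref{eq:iso}, the colorings then agree on the middle lines of these bands with probability at least $c$. Updating the two bands between these lines makes them equal. By Lemma~\ref{lem:moves}, $\Var_\mu$ is at most $C$ times the sum of the forms $Q$ of four translates of $W$.

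Next, take two colorings that agree outside $W$. Apply Lemma~\ref{lem:cut} at $x=0$, and then at $x=\lfloor n/2\rfloor$. With probability at least $c$, the disagreement is then confined to two non-adjacent rectangles, which we update. Each of these eight moves takes place in a translate of $B_{n/3}$. Hence $\Var_\mu\le C\,\Qc(\lfloor n/3\rfloor)$.

Iterating \eqref{eq:step} at most $C\log n$ times, and then using \eqref{eq:small}, we get $\Var_\mu\le n^C\sum_vQ_{\{v\}}$.
\end{proof}

\subsection{Proof of \eqref{eq:box}}

A fixed boundary cannot be resampled, so here dual paths do have to reach it. This is where we use Proposition~\ref{prop:cross}.

\begin{proof}[Proof of \eqref{eq:box}]
Let $W\subset B_n$ be a rectangle with $a$ columns and $b\le a$ rows, where $a\ge100$. Let $W_1$ and $W_2$ consist of its first and last $\lceil2a/3\rceil$ columns. Two colorings that agree outside $W$ give boundary conditions for $W_1$ that differ only on the column $J$ to its right.

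If $b\ge10$, choose a rectangle $U\subset W_1\cap W_2$ with $\lfloor b/5\rfloor$ columns and $b$ rows. On the edges meeting $U$, the measure $\phi^1_{W_1}$ is dominated by $\phi_U^1$. The dual of $\phi_U^1$ is the free measure on a translate of $[0,\lfloor b/5\rfloor]\times[0,b]$. By Proposition~\ref{prop:cross}, a dual path crosses it from bottom to top with probability at least $c(\log n)^{-2}$. Such a path blocks every open path through $W_1$ from $J$ to $W\setminus W_2$. If $b<10$, such a dual path has probability at least $c$ by finite energy.

By Lemma~\ref{lem:coup}, updating $W_1$ makes the colorings agree outside $W_2$ with probability at least $c(\log n)^{-2}$. Updating $W_2$ then makes them equal. By Lemma~\ref{lem:moves},
\[
Q_W\le C(\log n)^2\,(Q_{W_1}+Q_{W_2}).
\]
Starting from $W=B_n$ and always splitting the longer side, we reach rectangles of bounded size after at most $C\log n$ steps. With \eqref{eq:small}, this gives $\trel\le(C\log^2n)^{C\log n}$, which proves \eqref{eq:box}.
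\end{proof}

\end{document}
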